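\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}

\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}


\title{On the phase space of the periodic KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We construct global Birkhoff coordinates for the KP-II equation on $\T^2$. They define a real analytic
symplectic diffeomorphism on $H^s_0(\T^2)$ for every $s\ge 0$. As a consequence, all solutions in these spaces are
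almost periodic in time and their Sobolev norms remain bounded.
\end{abstract}

\section{Introduction}
Bourgain \cite{Bo} proved that the Kadomtsev--Petviashvili II equation (KP-II)
\begin{equation}\label{e:KP}
u_t+u_{xxx}-6uu_x+3\si^2\partial_x^{-1}u_{yy}=0
\end{equation}
on $\T^2:=(\R/2\pi\Z)^2$, with $3\si^2=1$, is globally well-posed in $H^s_0$ for every $s\ge0$. Here $H^s_0$
consists of the real functions in $H^s(\T^2)$ whose mean in $x$ vanishes, and $L^2_0:=H^0_0$. In particular, smooth
data give smooth solutions, and on bounded time intervals the solution depends continuously on the data in $L^2_0$.
We allow any $\si>0$, which after rescaling covers all rectangular tori.

Let $\langle f\rangle$ be the mean over $\T^2$, $\langle f,g\rangle:=\langle fg\rangle$, and
$\|f\|^2:=\langle|f|^2\rangle$. With respect to the symplectic form $\omega(f,g):=\langle\partial_x^{-1}f,g\rangle$,
equation \eqref{e:KP} reads $u_t=\partial_x\nabla\Ha$, where
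\[
\Ha(u):=\Big\langle\tfrac12u_x^2+u^3-\tfrac32\si^2(\partial_x^{-1}u_y)^2\Big\rangle,\qquad u\in H^1_0 .
\]
Let $J$ be the set of all $j=(m,n)\in\Z^2$ with $m\ge1$, and put
\[
\h^s:=\Big\{z\in\C^J\;\Big|\;\|z\|_s^2:=\sum_{j\in J}m|j|^{2s}|z_j|^2<\infty\Big\}.
\]
The map $\F u:=(\hat u(j)/\sqrt m)_{j\in J}$ identifies $H^s_0$ with $\h^s$ and $\omega$ with the form
$2\sum_j\im(z_j\overline{z_j'})$.

The Lax operator of KP-II is the heat operator, whose Bloch fibers are
\[
L_u(p):=-\si\partial_y+(\partial_x+p)^2-u\qquad(p\in\C),
\]
acting on functions on $\T^2$. The planar set $\{(\re p,\re E)\,|\,E\in\operatorname{spec}L_u(p)\}$ has one hole,
possibly empty, for each $j\in J$. The {\em action} $I_j(u)$ is the area of this hole divided by $\pi$; see
\eqref{e:action} in the Appendix. Our main result is that the actions belong to a global system of Birkhoff coordinates.

\begin{Th}\label{Th:main}
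For any $\si>0$ there is a map $\Om:L^2_0\to\h^0$, $u\mapsto(z_j(u))_{j\in J}$, such that
\begin{itemize}
\item[(i)] for every $s\ge0$, $\Om$ is a real analytic diffeomorphism of $H^s_0$ onto $\h^s$;
\item[(ii)] $\Om$ is symplectic, $\Om(0)=0$, and $d_0\Om=\F$;
\item[(iii)] $|z_j(u)|^2=I_j(u)$ for all $j\in J$, and $\|u\|^2=2\sum_j mI_j(u)$;
\item[(iv)] $\Ha\circ\Om^{-1}:\h^1\to\R$ depends only on $(|z_j|^2)_{j\in J}$.
\end{itemize}
\end{Th}

Thus $u\in L^2_0$ lies in $H^s_0$ if and only if $\sum_jm|j|^{2s}I_j(u)<\infty$. Every nonnegative sequence with this
property occurs, and the potentials that realize it form a compact torus. For the dynamics we obtain the following.

\begin{Th}\label{Th:dynamics}
Let $3\si^2=1$ and $s\ge0$, and let $u(t)$ be the solution of \eqref{e:KP} with $u(0)=u_0\in H^s_0$. There are real
numbers $\varkappa_j$, depending only on the actions of $u_0$, such that
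\[
z_j(u(t))=e^{i\varkappa_jt}z_j(u_0)\qquad(j\in J,\ t\in\R).
\]
The curve $\R\to H^s_0$, $t\mapsto u(t)$, is almost periodic, and $\sup_t\|u(t)\|_{H^s}$ is bounded in terms of $s$ and
$\|u_0\|_{H^s}$.
\end{Th}

The value of $\si$ is fixed in Theorem \ref{Th:dynamics} only in order to quote \cite{Bo}.

\vspace{0.3cm}

\noindent{\em Method of proof:} The guiding idea is due to Kappeler, Serier, and Topalov \cite{KST}. To show that the
Birkhoff map of KdV is onto in a given Sobolev space, they invert it near zero and push an arbitrary potential into
that neighborhood along the Hamiltonian flows $Y_j$ of the angle variables. These flows shrink the actions and do not
affect the regularity. In \cite{KST} the angles and a global Birkhoff map on a larger space are available from the
start. For KP-II we have neither, and we use the deformation to {\em construct} the Birkhoff map. The point is that the
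combination $Z=2\sum_jI_jY_j$ can be found without knowing the angles: it is the average of the radial vector field over the
torus action generated by the $I_j$. We then show $(1)$ that $Z$ can be linearized near zero, $(2)$ that its flow is
complete and carries every potential into this neighborhood, and $(3)$ that the resulting map preserves Sobolev regularity. No
theta functions, Abel map, or finite gap approximation are needed.

\vspace{0.3cm}

\noindent{\em Related work:} Birkhoff coordinates are known for several equations in one space variable, among them KdV
\cite{KP}, defocusing NLS \cite{GrK}, Benjamin--Ono \cite{GK}, and the Calogero--Sutherland derivative NLS \cite{Ba}.
For periodic KP-II, Krichever \cite{Kr} described the spectral curves of sufficiently regular potentials and proved that
finite gap potentials are dense. Action variables for finite gap solutions appear in \cite{KrP}; for KdV the formula goes back to
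\cite{FM}. The result closest to Theorem \ref{Th:dynamics} is due to Feldman, Kn{\"o}rrer, and Trubowitz \cite{FKT}, who
obtained almost periodicity for {\em real analytic} data from theta functions of infinite genus. Local well-posedness
slightly below $L^2$ is proved in \cite{HST}. To our knowledge the existence of Birkhoff coordinates for KP-II was open,
even near zero. So were almost periodicity and time independent $H^s$ bounds ($s>0$) for data of finite
smoothness. Note that $\Ha$ is indefinite and gives no such bound.

Several ingredients are borrowed. Averaging over a torus action is a known way to normal forms near an equilibrium
\cite{Zu,KuP}. Areas of holes as coordinates, and the passage to finite covers in Lemma \ref{Lem:monotone}, are modelled on
the theory of dimers and Harnack curves \cite{KO,KOS}. The reduction to two Fourier modes is that of \cite{KM,Po}, the
operators $\phi\,\partial_x^{-1}\phi^*$ generate the squared eigenfunction symmetries of KP (cf.\ \cite{OS}), and
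compactness is derived from a Parseval identity as in \cite{KP}.

\section{Proof of Theorem \ref{Th:main}}
All we need about the actions is contained in Theorem \ref{Th:actions} in the Appendix. Let
$X_j:=\partial_x\nabla I_j$, so that $\omega(X_j,\cdot)=dI_j$. For a bounded real sequence $\theta$ put
\[
X_\theta:=\sum_{j\in J}\theta_jX_j .
\]
By Theorem \ref{Th:actions}(ii) and the Orlicz--Pettis theorem, the series converges in $L^2$, uniformly for $\theta$ in any
cube $[-K,K]^J$. Each point of $L^2_0$ has a complex neighborhood on which these fields are holomorphic, uniformly bounded,
and hence, after shrinking it, uniformly Lipschitz. Therefore $X_\theta(u)$ is jointly continuous in $(\theta,u)$ if the cube
carries the product topology. The flow of $X_\theta$ preserves $\omega$ and, by Theorem \ref{Th:actions}(iii), all
actions. It also preserves $\|u\|$, since translation invariance gives $\langle X_j(u),u\rangle=-d_uI_j(u_x)=0$ for smooth
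$u$, and hence $\langle X_j(u),u\rangle=0$ for all $u$.

We call the ball $B_R:=\{u\in L^2_0\,|\,\|u\|<R\}$, $0<R\le\infty$, {\em complete} if all $X_\theta$ are complete on it.
By the preceding remarks small balls are complete. On a complete ball, Lemma \ref{Lem:Z} below provides a real analytic
vector field $Z$, independent of $R$, which commutes with translations and satisfies $Z(u)=u+O(\|u\|^2)$. Its local flow
$\varphi_t$ obeys
\begin{equation}\label{e:scaling}
\varphi_t^*\omega=e^{2t}\omega,\qquad I_j\circ\varphi_t=e^{2t}I_j,\qquad\|\varphi_t(u)\|=e^t\|u\| .
\end{equation}

\noindent{\em Step 1: a neighborhood of zero.} For $u$ in a small complex ball and $t\ge0$ one has
$\|\varphi_{-t}(u)\|\le2e^{-t}\|u\|$, and thus $\frac{d}{dt}\big(e^t\varphi_{-t}(u)\big)=O(e^{-t}\|u\|^2)$. Hence
\[
\Lambda(u):=\lim_{t\to\infty}e^t\varphi_{-t}(u)=u+O(\|u\|^2)
\]
exists uniformly and is holomorphic, and $\Lambda\circ\varphi_{-t}=e^{-t}\Lambda$ for $t\ge0$. On real potentials the
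maps $e^t\varphi_{-t}$ preserve $\omega$ and the norm and commute with translations, so $\Lambda$ does too. By the inverse
function theorem, $\Lambda$ is a diffeomorphism of $B_\varepsilon$ onto itself for some $\varepsilon>0$. By
\eqref{e:scaling} and Theorem \ref{Th:actions}(i),
\begin{equation}\label{e:modulus}
I_j(u)=\lim_{t\to\infty}e^{2t}I_j(\varphi_{-t}(u))=|\widehat{\Lambda(u)}(j)|^2/m .
\end{equation}
Summing over $j$, we find on $B_\varepsilon$
\begin{equation}\label{e:parseval}
\|u\|^2=2\sum_{j\in J}mI_j(u).
\end{equation}
Both sides are real analytic on $L^2_0$ by Theorem \ref{Th:actions}(ii). So \eqref{e:parseval} holds on all of $L^2_0$.

\vspace{2mm}
\noindent{\em Step 2: completeness.} For $u_0\in L^2_0$ and $0<c_1\le c_2$ let $\mathcal K$ be the set of all $u$ for which there is
$c\in[c_1,c_2]$ with $I_j(u)=cI_j(u_0)$ for all $j$. We claim that $\mathcal K$ is compact. Take $u^k\in\mathcal K$ with
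constants $c^k$. By \eqref{e:parseval}, $\|u^k\|^2=c^k\|u_0\|^2$, so along a subsequence $c^k\to c$ and $u^k\to u$ weakly. The
actions are weakly sequentially continuous, hence $I_j(u)=cI_j(u_0)$. Using \eqref{e:parseval} again we get
$\|u\|^2=c\|u_0\|^2=\lim\|u^k\|^2$, and the convergence is strong.

With $c_1=c_2=1$ the claim shows that $B_\infty=L^2_0$ is complete, so $Z$ is defined everywhere. By \eqref{e:scaling}, an
integral curve of $Z$ stays in one of the sets $\mathcal K$ on every bounded time interval. Thus $\varphi_t$ is a real
analytic diffeomorphism of $L^2_0$ for all $t\in\R$.

\vspace{2mm}
\noindent{\em Step 3: the deformation.} For $T\ge0$, $\varphi_{-T}$ maps $B_{e^T\varepsilon}$ diffeomorphically onto
$B_\varepsilon$. Therefore
\[
e^T\Lambda\circ\varphi_{-T}:B_{e^T\varepsilon}\to B_{e^T\varepsilon}
\]
is a real analytic diffeomorphism. Since $\Lambda\circ\varphi_{-t}=e^{-t}\Lambda$, these maps extend one another. They
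define a real analytic diffeomorphism of $L^2_0$ onto itself, again denoted by $\Lambda$. By \eqref{e:scaling} it is
symplectic and satisfies \eqref{e:modulus}, and it commutes with translations. Put $\Om:=\F\circ\Lambda$. This proves (ii), (iii),
and (i) for $s=0$. For $s>0$, (i) follows from Lemma \ref{Lem:regularity} below, applied to $\Lambda$ and $\Lambda^{-1}$.

By (ii) and (iii), $\Om$ transforms the flow of $X_j$ into the rotation $z_j\mapsto e^{it}z_j$. If $u$ is smooth, then so is its
orbit, and $d_u\Ha(X_j)=-d_uI_j(\partial_x\nabla\Ha)=0$ by Theorem \ref{Th:actions}(iv). Thus $\Ha\circ\Om^{-1}$ is invariant
under each rotation on $\bigcap_s\h^s$. By density and continuity it is invariant on $\h^1$ under simultaneous rotations of all
coordinates. This is (iv).
\finishproof

It remains to prove the two lemmas. Let $G:=(\R/2\pi\Z)^J$, a compact group in the product topology.

\begin{Lemma}\label{Lem:Z}
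On every complete ball there is a real analytic vector field $Z$, given by a formula independent of the radius, which
commutes with translations and satisfies $Z(u)=u+O(\|u\|^2)$ and \eqref{e:scaling}.
\end{Lemma}
\noindent{\em Proof of Lemma \ref{Lem:Z}.}
Let $\Phi_\theta$ be the time one map of $X_\theta$. The flow of $X_j$ preserves $\omega$ and $I_l$, hence $X_l$. So the flows of
the $X_j$ commute, and by Theorem \ref{Th:actions}(iii) they are $2\pi$-periodic. Thus, for finitely supported sequences,
$\Phi_{\theta+\theta'}=\Phi_\theta\Phi_{\theta'}$ and $\Phi_\theta$ depends only on $\theta$ modulo $2\pi$. By continuous
dependence on parameters, $\Phi_\theta(u)$ is jointly continuous for $\theta$ in a cube. Hence both properties extend to all bounded
sequences, and we obtain a continuous symplectic action of $G$ that fixes $0$.

As the cube is compact, each $u$ has a complex neighborhood on which the $\Phi_\theta$ are holomorphic, uniformly bounded, and
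continuous in $\theta$. The same then holds for $v\mapsto(d_v\Phi_\theta)^{-1}\Phi_\theta(v)$, because
$(d_v\Phi_\theta)^{-1}=d_{\Phi_\theta(v)}\Phi_{-\theta}$. So the Haar average
\[
Z(u):=\int_G(d_u\Phi_\theta)^{-1}\,\Phi_\theta(u)\,d\theta
\]
is real analytic, $G$-invariant, and of the form $u+O(\|u\|^2)$. Translations are linear, symplectic, and preserve the
actions. Hence they commute with $\Phi_\theta$ and with $Z$.

The integrand is the pull-back by $\Phi_\theta$ of the radial field $u\mapsto u$. The Lie derivative along the radial field
multiplies both $\omega$ and $\|u\|^2$ by $2$, and both are $G$-invariant. Therefore $\mathcal L_Z\omega=2\omega$ and
$\mathcal L_Z\|u\|^2=2\|u\|^2$. Finally, $[Z,X_j]=0$ gives
\[
d(\mathcal L_ZI_j)=\mathcal L_Z\big(\omega(X_j,\cdot)\big)=2\,dI_j .
\]
Since $\mathcal L_ZI_j$ and $I_j$ vanish at $0$, we get $\mathcal L_ZI_j=2I_j$, and \eqref{e:scaling} follows.
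\finishproof

\begin{Lemma}\label{Lem:regularity}
Let $F:L^2_0\to L^2_0$ be real analytic and commute with translations. For any $s>0$ it restricts to a real analytic map
$H^s_0\to H^s_0$ which is bounded on bounded sets.
\end{Lemma}
\noindent{\em Proof of Lemma \ref{Lem:regularity}.}
A closed ball $K$ of $H^s_0$ centered at $0$ is translation invariant and compact in $L^2$. So for some $\delta>0$, $F$ extends
to a bounded holomorphic map on the complex $4\delta$-neighborhood of $K$ in $L^2$. The extension commutes with the
translations $\tau_h$, $h\in\R^2$. Let $P_N$ be the projection onto the frequencies $|\xi|\le N$, with $N$ dyadic. Choose $N_0$
such that $\|u-P_{N_0}u\|<\delta$ on $K$.

Let $v$ be complex, $\|v-u\|<\delta$ with $u\in K$, and $N\ge N_0$. There is $c=c(K,\delta)>0$ such that for $h\in\C^2$ with
$|\im h|\le2c/N$, both $\tau_hP_Nv$ and $\tau_hP_{2N}v$ are within $3\delta$ of $\tau_{\re h}u$. Put $v_N:=(P_{2N}-P_N)v$ and
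$g_N:=F(P_{2N}v)-F(P_Nv)$. By analytic continuation in $h$, the Fourier coefficients of $F(\tau_hP_{2N}v)-F(\tau_hP_Nv)$ are
$e^{i\xi\cdot h}\hat g_N(\xi)$. By Cauchy's estimate the norm of this difference is at most $C\|v_N\|$. Taking $h$
imaginary along the coordinate axes gives $\|e^{c|\xi|/N}\hat g_N\|_{\ell^2}\le C\|v_N\|$. In the same way,
$e^{c|\xi|/N_0}\widehat{F(P_{N_0}v)}$ is bounded in $\ell^2$. Hence for dyadic $M$,
\[
\|(P_{2M}-P_M)F(v)\|\le Ce^{-cM/N_0}+C\sum_{N\ge N_0}e^{-cM/N}\|v_N\| .
\]
The kernel $(M/N)^se^{-cM/N}$ is summable over dyadic values of $M/N$, so $\|F(v)\|_{H^s}\le C(1+\|v\|_{H^s})$. Finally, a locally
bounded map into $H^s$ with holomorphic Fourier coefficients is holomorphic.
\finishproof

\section{Proof of Theorem \ref{Th:dynamics}}
Assume first that $u_0$ is smooth. By Theorem \ref{Th:main}(i),(ii), the curve $z(t):=\Om(u(t))$ solves
$\dot z_j=i\,\partial_{\bar z_j}(\Ha\circ\Om^{-1})$. By Theorem \ref{Th:main}(iv), wherever $z_j\ne0$ the right hand side equals
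$i\varkappa_jz_j$ with $\varkappa_j$ real and depending only on the actions. The actions are conserved by Theorem
\ref{Th:actions}(iv). This gives the formula for $z_j(u(t))$.

For general $u_0$ take smooth $u^k_0\to u_0$ in $L^2_0$. By \cite{Bo}, $z_j(u^k(t))\to z_j(u(t))$ uniformly on bounded time
intervals. If $z_j(u_0)=0$, it follows that $z_j(u(t))=0$, and we put $\varkappa_j:=0$. Otherwise the characters
$e^{i\varkappa_j(u_0^k)t}$ converge locally uniformly, so the numbers $\varkappa_j(u^k_0)$ have a limit $\varkappa_j$, and the
formula holds for $u_0$. Rotating the Birkhoff coordinates of $u^k_0$ keeps it smooth and does not change
$\varkappa_j(u^k_0)$. Hence $\varkappa_j$ depends only on the actions of $u_0$.

If $u_0\in H^s_0$, the map $U:G\to H^s_0$, $U(\theta):=\Om^{-1}\big((e^{i\theta_j}z_j(u_0))_j\big)$, is continuous, and
$u(t)=U(t\varkappa)$. As $G$ is a compact group, $u$ is almost periodic. Finally, $\|\Om(u(t))\|_s$ is constant. The uniform
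bound follows from Lemma \ref{Lem:regularity} for $s>0$ and from \eqref{e:parseval} for $s=0$.
\finishproof

\section{Appendix}
Here we define the actions and prove the properties used above. We write $p=\al+i\be$, $\xi=(\xi_1,\xi_2)\in\Z^2$, and
$e_\xi:=e^{i(\xi_1x+\xi_2y)}$. We repeatedly use
\begin{equation}\label{e:sum}
\sum_{k\in\Z}\frac1{b^2+(c+hk)^2}\le\frac1{b^2}+\frac{\pi}{bh}\qquad(b,h>0,\ c\in\R).
\end{equation}

\noindent{\em The spectrum.} The domain of $L_u(p)$ is $\W:=\{f\,|\,f,f_y,f_{xx}\in L^2\}$. It is a Banach algebra of continuous
functions, because $(1+\xi_1^2+|\xi_2|)^{-1}\in\ell^2$. If $R$ is a Fourier multiplier with symbol in $\ell^2$ and
$v\in L^2$, the Hilbert--Schmidt norm of $vR$ is $\|v\|\,\|R\|_{\ell^2}$, and
\begin{equation}\label{e:HS}
\|R^{1/2}vR^{1/2}\|^2_{HS}=\sum_\zeta|\hat v(\zeta)|^2\sum_\xi|R(\xi)R(\xi+\zeta)| .
\end{equation}
The inner sum is at most $\|R\|_{\ell^2}^2$ and tends to $0$ as $|\zeta|\to\infty$. So $v\mapsto R^{1/2}vR^{1/2}$ maps weakly
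convergent sequences to norm convergent ones.

Take $R=(E-L_0(p))^{-1}$ with $\re E=\al^2+\kappa$. The symbol of $E-L_0(p)$ has real part $\kappa+(\be+\xi_1)^2$. By
\eqref{e:sum}, $\|R\|_{\ell^2}$ is arbitrarily small, uniformly in $p$ and $\im E$, in two cases: if $\kappa$ is large and
positive, and if $\kappa=-\varrho^2$ with $\varrho$ large and at distance at least $1/8$ from $\pm\be+\Z$. For $u$ in a given
ball these vertical lines are therefore free of spectrum, and on them
\[
(E-L_u(p))^{-1}=R^{1/2}(1+R^{1/2}uR^{1/2})^{-1}R^{1/2}.
\]
Thus the resolvent is compact, and it is norm continuous in $(p,u)$ when the ball carries the {\em weak} topology. Up to
the statement of Theorem \ref{Th:actions}, continuity in $u$ refers to this topology.

Conjugation by $e^{iy}$ shows that the spectrum is invariant under $i\si\Z$. We count eigenvalues modulo $i\si\Z$, with
algebraic multiplicities. To the right of each of the above lines there are as many as for $u=0$. Hence their real parts form an
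infinite sequence $r_0\ge r_1\ge\dots$ of continuous functions of $(p,u)$, and
\begin{equation}\label{e:parabola}
|r_l(p,u)-\al^2|\le C(l,\|u\|).
\end{equation}
The spectrum at $p+i$ equals the one at $p$. For real $u$, the spectrum at $\bar p$ is its complex conjugate. So $r_l$ is even
and $1$-periodic in $\be$. Let $S_l:=\{l/2<\be<(l+1)/2\}$.

\begin{Lemma}\label{Lem:monotone}
For $u\in L^2_0$ and $l\ge0$, $r_l$ is harmonic in $S_l$ and $\partial_\be r_l<0$ there. Moreover, omitting terms with negative
index,
\begin{equation}\label{e:separation}
r_{l-1}>r_l>r_{l+1}\ \mbox{ in } S_l,\qquad r_{m-2}>r_{m-1}\ge r_m>r_{m+1}\ \mbox{ if }\be=m/2,\ m\ge1 .
\end{equation}
\end{Lemma}
\noindent{\em Proof of Lemma \ref{Lem:monotone}.}
We use a theorem of Angenent and Fiedler \cite[\S\,2]{AF}. Consider $\psi_y=\psi_{xx}+b\psi_x+c\psi$ on a circle, with real
valued, real analytic coefficients that are periodic in $y$. List the eigenvalues $\gamma_0,\gamma_1,\dots$ of the period map by nonincreasing
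modulus, with algebraic multiplicities. Then $|\gamma_{2k}|>|\gamma_{2k+1}|$ for all $k\ge0$. (This is the
Perron--Frobenius property of the exterior power of order $2k+1$ of the period map.)

Let $u$ be a trigonometric polynomial and $N$ even. Apply this theorem, after rescaling $y$, to
$\si\psi_y=(\partial_x+\al)^2\psi-u\psi$ on $\R/2\pi N\Z$. By Floquet theory the numbers $\frac\si{2\pi}\log|\gamma_k|$ are the
$r_l(\al+ic/N)$ with $l\ge0$ and $c\in\Z/N\Z$. We index them by $c\in\Z$, setting $R_c:=r_l(\al+ic/N)$, where $l$ is
determined by
\[
c/N\in[\,l/2,(l+1)/2)\cup[-(l+1)/2,-l/2).
\]
For $u=0$ one has $R_c=\al^2-(c/N)^2$, and so $\min_{|c|\le k}R_c>\max_{|c|>k}R_c$ for every $k$. Along the segment from $0$ to $u$ both
sides are continuous. They cannot become equal, since that would mean $|\gamma_{2k}|=|\gamma_{2k+1}|$. Thus $R_c$ is strictly
decreasing for $c\ge0$. As $N$ is arbitrary, $\be\mapsto r_l$ is strictly decreasing on $[l/2,(l+1)/2]$.

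This monotonicity implies \eqref{e:separation}. Indeed, for fixed $\al$ the maximum of $r_l$ is attained at $\be=l/2$ and
the minimum at $\be=(l+1)/2$, so $\min r_{l-1}\ge\max r_l$. In particular, in $S_l$ the function $r_l$ is the real part of a simple
eigenvalue, and hence harmonic.

For general $u\in L^2_0$, approximation shows that $r_l$ is harmonic in $S_l$ with $\partial_\be r_l\le0$. If
$\partial_\be r_l$ vanished at one point, it would vanish identically. Then $r_l$ would be affine in $\al$, contradicting
\eqref{e:parabola}. So $\partial_\be r_l<0$, and \eqref{e:separation} follows as before.
\finishproof

\noindent{\em The actions.} For $p\in S_l$ and $u\in L^2_0$ there is exactly one eigenvalue in $\C/i\si\Z$ with real part
$r_l$, and it is simple. It extends continuously in $(p,u)$ to the closed strip, because the spectrum is discrete and continuous
and $S_l$ and balls are convex. Lifting it along the segments from $0$ to $u$, we obtain a continuous function $E(p,u)$ on
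$\overline{S_l}$, holomorphic in $S_l$, with $E(p,0)=p^2$.

If $\tilde u(x,y):=u(x+y,y)$, a change of variables gives
\[
E(p,\tilde u)-p^2=E(p-\si/2,u)-(p-\si/2)^2 .
\]
Since $u\mapsto\tilde u$ is unitary and closed balls are weakly compact, $E-p^2$ is bounded on each strip.

On the line $\be=m/2$, $m\ge1$, let $E^+$ and $E^-$ be the boundary values from $S_m$ and $S_{m-1}$. For $p\in S_m$ the
eigenvalue with real part $r_{m-1}$ is $\overline{E(\bar p+im)}$. So on the line, $E^+$ and $\overline{E^-}$ are the two
eigenvalues with real parts $r_m$ and $r_{m-1}$. By \eqref{e:separation} this pair is isolated. It is invariant under complex
conjugation modulo $i\si\Z$, since $\bar p=p-im$. Looking at its sum we see that $\im(E^+-E^-)\in\frac\si2\Z$, and by
continuity in $u$ this number is $0$. Define
\[
\nu_m(\al):=\tfrac2\si\im E^\pm(\al+im/2)=2m\al/\si+O(1).
\]
The function $\nu_m$ is continuous in $(\al,u)$. It is nondecreasing in $\al$, because $\partial_\al\im E=-\partial_\be r_m>0$ in
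$S_m$. If $r_m<r_{m-1}$, then $E^+$ is its own conjugate modulo $i\si\Z$, so $\nu_m\in\Z$. Consequently, where $\nu_m\notin\Z$
we have $E^+=E^-$, this eigenvalue is simple, and $E$ is holomorphic across the line.

Let $j=(m,n)\in J$. A positively oriented circle or rectangle $\Gamma$ in the strip $|\be-m/2|<1/2$ is called {\em admissible} if
it meets the line $\be=m/2$ in two points $\al_\pm+im/2$ with $n-1<\nu_m(\al_-)<n<\nu_m(\al_+)<n+1$. We put
\begin{equation}\label{e:action}
I_j(u):=\frac1\pi\oint_\Gamma E(p,u)\,dp=\frac1\pi\int_{\{\nu_m=n\}}(r_{m-1}-r_m)(\al+im/2)\,d\al\ \ge0 .
\end{equation}
The second expression is obtained by collapsing $\Gamma$ onto the line. It shows that $I_j$ is independent of $\Gamma$ and that
$\pi I_j$ is the area described in the Introduction.

\begin{Th}\label{Th:actions}
The actions and the fields $X_j=\partial_x\nabla I_j$ have the following properties.
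\begin{itemize}
\item[(i)] $I_j:L^2_0\to\R$ and $X_j:L^2_0\to L^2_0$ are real analytic. $I_j$ is translation invariant and weakly sequentially
continuous, and $I_j(u)=|\hat u(j)|^2/m+O(\|u\|^3)$.
\item[(ii)] Every $u_*\in L^2_0$ is the center of a complex ball on which all $I_j$ and $X_j$ are holomorphic and
\[
\sum_jm|I_j(u)|\le C,\qquad\sum_j|\langle X_j(u),h\rangle|\le C\|h\|\quad(h\in L^2).
\]
\item[(iii)] All actions are constant along any integral curve $u(t)$ of $X_j$ in $L^2_0$. If the curve is defined on $[0,2\pi]$,
then $u(2\pi)=u(0)$.
\item[(iv)] If $u$ is smooth, then $d_uI_j(\partial_x\nabla\Ha(u))=0$.
\end{itemize}
\end{Th}

\noindent{\em Proof of (i).} A contour that is admissible for $u$ remains admissible along the tail of any sequence converging weakly
to $u$. This gives the weak continuity. Translation invariance is clear. On $\Gamma$ the eigenvalue $E$ is simple, so it extends
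holomorphically to complex potentials near $u$. Locally in $(p,u)$ we may choose holomorphic eigenfunctions $\phi,\phi^*\in\W$
of $L_u(p)$ and of its transpose, with $\langle\phi\phi^*\rangle=1$. Then $d_uE(g)=-\langle g\phi\phi^*\rangle$, and
\begin{equation}\label{e:Xj}
X_j=-\frac1\pi\oint_\Gamma\partial_x(\phi\phi^*)\,dp
\end{equation}
is holomorphic with values in $L^2$. The expansion at zero is obtained from \eqref{e:log} below.

\vspace{2mm}
\noindent{\em Proof of (ii).} For $j=(m,n)$ put
\[
p_j:=\frac{\si n}{2m}+\frac{im}2,\quad P_j(\xi):=\xi_1(\xi_1+m)+i\si\Big(\xi_2-\frac nm\xi_1\Big),\quad
\rho_j:=\frac1{1+|P_j|}.
\]
The zeros of $P_j$ are $\xi^1:=0$ and $\xi^2:=-j$, and $\rho_j(-j-\xi)=\rho_j(\xi)$. Let $\chi_j(\xi):=|\xi_1|/m$ if
$|\xi_1|>2m$, and $\chi_j(\xi):=0$ otherwise. We claim that
\begin{equation}\label{e:rho}
\sup_j\|\rho_j\|_{\ell^2}<\infty,\qquad\sup_\xi\sum_j\chi_j(\xi)^2\rho_j(\xi)^2<\infty,
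\end{equation}
\begin{equation}\label{e:rho2}
\lim_{|j|\to\infty}\,\sup_\xi\rho_j(\xi)\rho_j(\xi+\zeta)=0\qquad\mbox{if }\zeta_1\ne0 .
\end{equation}
By \eqref{e:sum}, $\sum_{\xi_2}\rho_j^2\le C(1+|\xi_1||\xi_1+m|)^{-1}$, which gives the first bound. For $|\xi_1|>2m$,
\eqref{e:sum} gives $\sum_n\rho_j(\xi)^2\le C\xi_1^{-2}$, and the second bound follows from $\sum m^{-2}<\infty$. For
\eqref{e:rho2}, suppose that $|P_j|\le K$ at $\xi$ and at $\xi+\zeta$. Subtracting the imaginary parts shows that $|n|/m$ is bounded. If
$m>2K$, the real parts force $\xi_1$ and $\xi_1+\zeta_1$ to lie in $\{0,-m\}$, so $m=|\zeta_1|$. Hence $j$ ranges over a finite
set.

\vspace{1mm}
{\em Reduction to two modes.} For $(p,E)\in\C^2$ put $\la_1:=E-p^2$ and $\la_2:=\la_1+2im(p-p_j)$. The symbol of $E-L_0(p)$ is
\[
Q(\xi)=P_j(\xi)+\frac{\xi_1+m}m\,\la_1-\frac{\xi_1}m\,\la_2 .
\]
Let $|\la_1|,|\la_2|\le r:=\min(1,\si)/4$. Then $Q(\xi^k)=\la_k$, and $|Q|\ge|P_j|/2$ at all other points. Let $R$ be the
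multiplier with symbol $0$ at $\xi^1,\xi^2$ and $1/Q$ elsewhere, so that $|R|\le C\rho_j$.

Let $\delta>0$ be a small constant depending only on $\si$. Choose a trigonometric polynomial $a\in L^2_0$ with
$\|u_*-a\|<\delta/2$, and consider all potentials
\begin{equation}\label{e:family}
u=\tau a+v,\qquad0\le\tau\le1,\quad\|v\|<\delta,
\end{equation}
where $v$ is complex with zero mean in $x$. This convex family contains $0$ and a complex ball around $u_*$. Below, $o(1)$ refers to
$|j|\to\infty$ and is uniform on the family. By \eqref{e:HS}, \eqref{e:rho}, and \eqref{e:rho2}, the operator
$T:=R^{1/2}uR^{1/2}$ on $L^2$ and the functions $R^{1/2}ue_{\xi^k}$ have norms at most $C\delta+o(1)$, with $C=C(\si)$. The same holds
with the transpose $R^\top$ and $e_{-\xi^k}$. So for large $|j|$ we can define
\[
\phi_k:=(1+Ru)^{-1}e_{\xi^k}=e_{\xi^k}-R^{1/2}(1+T)^{-1}R^{1/2}ue_{\xi^k},\quad
\phi_k^*:=(1+R^\top u)^{-1}e_{-\xi^k}.
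\]
The Schur complement of $E-L_u(p)$ is the $2\times2$ matrix
\[
S_{lk}=\la_k\delta_{lk}+\widehat{u\phi_k}(\xi^l),\qquad d_uS_{lk}(g)=\langle\phi_l^*\,g\,\phi_k\rangle .
\]
The zeros of $\det S$ in $E$ are the eigenvalues, with multiplicities. Since $\hat u(0)=0$ and $|\hat u(\pm j)|\le\delta$ for
large $|j|$, we can fix $\delta$, and then $j_0=j_0(a)$, such that $|S_{lk}-\la_k\delta_{lk}|\le r/30$ for $|j|\ge j_0$. If $a=0$,
no restriction on $j$ is needed.

Let $\Gamma_j$ be the circle $|p-p_j|=r/(3m)$. For $p\in\Gamma_j$ and $|\la_1|\le r/3$ we have $r/3\le|\la_2|\le r$. By
Rouch{\'e}'s theorem, $\det S/S_{22}$ has exactly one zero in $|\la_1|<r/3$, namely
\[
\la(p)=-\frac1{2\pi i}\oint_{|\la_1|=r/3}\Big[\log\frac{S_{11}}{\la_1}+\log\Big(1-\frac{S_{12}S_{21}}{S_{11}S_{22}}\Big)\Big]d\la_1 .
\]
For real $u$, continuation of simple eigenvalues from $u=0$ shows that $p^2+\la(p)=E(p,u)$. At the points $p_j\pm r/(3m)$ we get
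$0<\pm(\nu_m-n)<4r/(3\si)<1$, so $\Gamma_j$ is admissible. The first logarithm is holomorphic in $p$ inside $\Gamma_j$, and therefore
\begin{equation}\label{e:log}
I_j(u)=\frac i{2\pi^2}\oint_{\Gamma_j}\oint_{|\la_1|=r/3}\log\Big(1-\frac{S_{12}S_{21}}{S_{11}S_{22}}\Big)\,d\la_1\,dp .
\end{equation}
This formula extends $I_j$ holomorphically to the family \eqref{e:family}. For $a=0$ the integrand is
$-\hat u(j)\hat u(-j)/(\la_1\la_2)+O(\|u\|^3)$, and taking residues gives the expansion in (i).

\vspace{1mm}
{\em Summation over $j$.} Fix an even, strictly positive sequence $\mu_0$ on $\Z^2$ with sum $1/4$. Put
\[
\mu(\xi):=\mu_0(\xi)+\frac{|\hat v(\xi)|^2+|\hat v(-\xi)|^2}{8\delta^2},\qquad w:=\sum_{k\ge0}\mu^{*k},
\]
where $\mu^{*k}$ is the $k$-fold convolution. Then $w$ is even and positive, $\sum w\le2$, $w(0)\ge1$, and $\mu*w\le w$. In
particular $w(\xi-\zeta)\le w(\xi)/\mu_0(\zeta)$.

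For $k=1,2$ put $w_k:=w(\cdot-\xi^k)$ and $|f|_q:=\|\hat f/\sqrt{w_k}\|_{\ell^q}$. The Cauchy--Schwarz inequality gives
$|vf|_\infty\le3\delta|f|_2$. By \eqref{e:rho}, $|R^{1/2}f|_2\le C|f|_4$ and $|R^{1/2}f|_4\le C|f|_\infty$. Hence
$R^{1/2}vR^{1/2}$ has norm at most $C\delta$ with respect to $|\cdot|_4$. By \eqref{e:rho2} and the bound on shifts of $w$, the
norm of $R^{1/2}aR^{1/2}$ is $o(1)$. So we may assume that $\delta$ and $j_0$ were chosen such that $T$ has norm at most $1/2$ with
respect to $|\cdot|_4$.

From now on constants may depend on $a$. We have $|ue_{\xi^k}|_\infty\le C$, hence $|\phi_k|_2\le C$, and hence
$|u\phi_k|_\infty\le C$. Now use $\phi_k=e_{\xi^k}-Ru\phi_k$, and argue in the same way for $\phi^*_k$. With
$f_k:=\rho_j\sqrt{w_k}$ this yields
\begin{equation}\label{e:envelope}
|S_{12}|+|S_{21}|\le C\sqrt{w(j)},\qquad|\hat\phi_k(\xi)|+|\hat\phi^*_k(-\xi)|\le Cf_k(\xi).
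\end{equation}
Since $\Gamma_j$ has length $O(1/m)$, \eqref{e:log} gives $m|I_j|\le Cw(j)$, which is summable.

Next let $h$ be a trigonometric polynomial. By \eqref{e:envelope},
\[
\frac1m|d_uS_{lk}(h_x)|\le C\sum_{\xi,\eta}\frac{|\eta_1-\xi_1|}m\,f_l(\eta)\,|\hat h(\eta-\xi)|\,f_k(\xi),
\]
and $|\eta_1-\xi_1|/m\le5+\chi_j(\xi-\xi^k)+\chi_j(\eta-\xi^l)$. By the symmetry $\xi\mapsto-j-\xi$, the number
$b_j:=\|\chi_j(\cdot-\xi^k)f_k\|_{\ell^2}$ does not depend on $k$. By \eqref{e:rho}, $\sum_jb_j^2\le C$ and
$\|f_k\|_{\ell^1}\le C$. So by Young's inequality the terms containing $\chi_j$ contribute at most $Cb_j\|h\|$, and the remaining
term at most $C\|h\|$. If $l\ne k$, the Cauchy--Schwarz inequality in $(\xi,\eta)$ gives the better bound $Cc_j$ for the remaining term,
where
\[
c_j^2:=(w*w*|\hat h|^2)(j)+(w*w*|\hat h|^2)(-j),\qquad\sum_jc_j^2\le4\|h\|^2 .
\]
Differentiating \eqref{e:log} we conclude that
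\[
|\langle X_j(u),h\rangle|=|d_uI_j(h_x)|\le C\sqrt{w(j)}\,\big(c_j+b_j\|h\|\big)+Cw(j)\|h\| .
\]
The sum over $|j|\ge j_0$ is at most $C\|h\|$. In particular these $X_j$ are bounded and weakly holomorphic, hence holomorphic, with
values in $L^2$. The finitely many remaining indices are covered by (i), after shrinking the ball.

\vspace{2mm}
\noindent{\em Proof of (iii).} Let $p\in\Gamma$ and $q\notin\Gamma+i\Z$, and put $D:=\partial_x+q-p$. Regard $\phi$ and $\phi^*$ as
multiplication operators. The eigenvalue equations give
\begin{align*}
L_u(q)\,\phi&=\phi\,(E-\si\partial_y+D^2)+2(\phi_x+p\phi)\,D,\\
\phi^*L_u(q)&=(E-\si\partial_y+D^2)\,\phi^*-2D\,(\phi^*_x-p\phi^*).
\end{align*}
Hence $[L_u(q),\phi D^{-1}\phi^*]=2\partial_x(\phi\phi^*)$ as operators from $\W$ to $L^2$. The operator
\[
A_\Gamma(q):=-\frac1{2\pi}\oint_\Gamma\phi\,(\partial_x+q-p)^{-1}\phi^*\,dp
\]
is bounded on $L^2$ and on $\W$. By \eqref{e:Xj}, along an integral curve of $X_j$ we have
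$\frac d{dt}L_{u(t)}(q)=[A_\Gamma(q),L_{u(t)}(q)]$, as long as $\Gamma$ is admissible. Let $W_\Gamma(t,q)$ solve
$\dot W=A_\Gamma(q)W$ with $W(0)=1$. Then
\begin{equation}\label{e:similar}
L_{u(t)}(q)\,W_\Gamma(t,q)=W_\Gamma(t,q)\,L_{u(0)}(q).
\end{equation}
So the spectrum at $q$ is locally constant in $t$, and by continuity this holds for every $q\in\C$. It follows that $E(\cdot,u(t))$ does not
depend on $t$. Therefore all actions are conserved, and $\Gamma$ remains admissible along the whole curve.

Now take admissible rectangles $\Gamma$ and $\Gamma'$, with $\Gamma$ in the interior of $\Gamma'$, and let $\mathcal R$ be the open
region between them. In $\mathcal R$ the eigenvalue $E$ is simple and holomorphic. If $q\notin\overline{\mathcal R}+i\Z$, then
$A_{\Gamma'}(q)=A_\Gamma(q)$ by Cauchy's theorem. If $q\in\mathcal R$, the integrand has a single pole in $\mathcal R$, at $p=q$, and
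\[
A_{\Gamma'}(q)-A_\Gamma(q)=i\,\Pi_t,\qquad\Pi_tf:=\phi\cdot\frac1{2\pi}\int_0^{2\pi}\phi^*f\,dx
=\sum_{k\in\Z}\langle e^{-iky}\phi^*,f\rangle\,e^{iky}\phi ,
\]
where $\phi,\phi^*$ are evaluated at $(q,u(t))$. Thus $\Pi_t$ is the strongly convergent sum of the Riesz projections of
$L_{u(t)}(q)$ at the points of $E(q)+i\si\Z$. So it is a projection, and $\Pi_tW_\Gamma=W_\Gamma\Pi_0$ by \eqref{e:similar}. Hence
\[
W_{\Gamma'}(t,q)=W_\Gamma(t,q)\,e^{it\Pi_0},\qquad\mbox{and}\qquad W_{\Gamma'}(2\pi,q)=W_\Gamma(2\pi,q).
\]
Since $A_\Gamma(q+i)=e^{-ix}A_\Gamma(q)e^{ix}$, the last identity also holds on $\mathcal R+i\Z$.

The functions $W_\Gamma(2\pi,\cdot)$ and $W_{\Gamma'}(2\pi,\cdot)$ therefore glue to an entire function with values in the bounded
operators on $L^2$. Its norm is invariant under $q\mapsto q+i$. It tends to the identity as $|\re q|\to\infty$, because
$\|A_\Gamma(q)\|=O(1/|\re q|)$. By Liouville's theorem it is the identity, and \eqref{e:similar} gives $u(2\pi)=u(0)$.

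\vspace{2mm}
\noindent{\em Proof of (iv).} Put
\[
B:=-4(\partial_x+p)^3+6u(\partial_x+p)+3u_x+3\si\partial_x^{-1}u_y .
\]
A direct computation shows that $[B,L_u(p)]$ is multiplication by
\[
u_{xxx}-6uu_x+3\si^2\partial_x^{-1}u_{yy}=-\partial_x\nabla\Ha(u).
\]
For smooth $u$ the eigenfunctions are smooth, so
$d_uE(\partial_x\nabla\Ha)=\langle\phi^*,[B,L_u(p)]\phi\rangle=0$. Integrating over $\Gamma$ proves (iv).
\finishproof

\begin{thebibliography}{99}

\bibitem{AF} S. Angenent, B. Fiedler, {\em The dynamics of rotating waves in scalar reaction diffusion equations},
Trans. Amer. Math. Soc. 307 (1988), 545--568.

\bibitem{Ba} R. Badreddine, {\em Complete integrability of the Calogero--Sutherland DNLS equation on $L^2_+(\T)$},
arXiv:2609.23625.

\bibitem{Bo} J. Bourgain, {\em On the Cauchy problem for the Kadomtsev--Petviashvili equation},
Geom. Funct. Anal. 3 (1993), 315--341.

\bibitem{FKT} J. Feldman, H. Kn{\"o}rrer, E. Trubowitz, {\em Riemann surfaces of infinite genus},
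CRM Monograph Series 20, AMS, 2003.

\bibitem{FM} H. Flaschka, D. McLaughlin, {\em Canonically conjugate variables for the Korteweg--de Vries equation and the Toda
lattice with periodic boundary conditions}, Progr. Theoret. Phys. 55 (1976), 438--456.

\bibitem{GK} P. G{\'e}rard, T. Kappeler, {\em On the integrability of the Benjamin--Ono equation on the torus},
Comm. Pure Appl. Math. 74 (2021), 1685--1747.

\bibitem{GrK} B. Gr{\'e}bert, T. Kappeler, {\em The defocusing NLS equation and its normal form}, EMS, 2014.

\bibitem{HST} S. Herr, R. Schippa, N. Tzvetkov, {\em The Cauchy problem for the periodic Kadomtsev--Petviashvili--II equation
below $L^2$}, arXiv:2407.12222.

\bibitem{KM} T. Kappeler, B. Mityagin, {\em Estimates for periodic and Dirichlet eigenvalues of the Schr{\"o}dinger operator},
SIAM J. Math. Anal. 33 (2001), 113--152.

\bibitem{KP} T. Kappeler, J. P{\"o}schel, {\em KdV \& KAM}, Springer, 2003.

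\bibitem{KST} T. Kappeler, F. Serier, P. Topalov, {\em On the symplectic phase space of KdV}, arXiv:0710.1381.

\bibitem{KO} R. Kenyon, A. Okounkov, {\em Planar dimers and Harnack curves}, Duke Math. J. 131 (2006), 499--524.

\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, {\em Dimers and amoebae}, Ann. of Math. 163 (2006), 1019--1056.

\bibitem{Kr} I. Krichever, {\em Spectral theory of two-dimensional periodic operators and its applications},
Russian Math. Surveys 44:2 (1989), 145--225.

\bibitem{KrP} I. Krichever, D. H. Phong, {\em On the integrable geometry of soliton equations and $N=2$ supersymmetric gauge
theories}, J. Differential Geom. 45 (1997), 349--389.

\bibitem{KuP} S. Kuksin, G. Perelman, {\em Vey theorem in infinite dimensions and its application to KdV},
Discrete Contin. Dyn. Syst. 27 (2010), 1--24.

\bibitem{OS} A. Orlov, E. Schulman, {\em Additional symmetries for integrable equations and conformal algebra representation},
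Lett. Math. Phys. 12 (1986), 171--179.

\bibitem{Po} J. P{\"o}schel, {\em Hill's potentials in weighted Sobolev spaces and their spectral gaps}, arXiv:0908.0491.

\bibitem{Zu} N. T. Zung, {\em Convergence versus integrability in Birkhoff normal form}, Ann. of Math. 161 (2005), 141--156.

\end{thebibliography}

\end{document}
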